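\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\load}{load}
\DeclareMathOperator{\sort}{sort}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\begin{abstract}
A cloud of $n$ points in $\R^m$ is an orbit of the symmetric group, and the distance between two orbits is, up to normalization, the quadratic Wasserstein distance. A basic problem in invariant learning is to represent clouds by vectors without distorting this distance too much. The best bound in the literature known to us is $O(n^2)$, and representations that sort projections cannot beat the order $\sqrt n$. We construct a permutation invariant map into Hilbert space with distortion $\exp(O(\sqrt{\log n\log\log n}))=n^{o(1)}$. The bound is independent of $m$ and holds for all pairs of clouds. A convex program attaches to each cloud a hierarchy of conformal metrics that depends stably on the cloud. We then use a branching process to replace the test functions adapted to these metrics by fixed test functions with Lipschitz weights. As a consequence, a nearly linear number of measurements attains the same distortion at any prescribed precision.
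\end{abstract}

\title[Permutation invariant measurements]{Complete permutation invariant measurements with subpolynomial distortion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let a finite group $G$ act orthogonally on a Euclidean space of signals. To process signals modulo $G$ with linear tools, one needs an invariant map $\Phi$ into a Hilbert space for which $\|\Phi(x)-\Phi(x')\|$ is comparable to $\min_{g\in G}\|x-gx'\|$. The ratio of the best constants in this comparison is the \emph{distortion} of $\Phi$. The infimum of the distortions is the \emph{Euclidean distortion} of the orbit space, denoted $c_2$.

Cahill, Contreras and Contreras Hip \cite{CCC} constructed complete invariants with an upper Lipschitz bound for cyclic groups. They raised the questions of lower Lipschitz bounds and of more general actions, and they expected any lower bound to deteriorate as the dimension grows. Bi-Lipschitz invariants are now known for every finite group \cite{CIMP}. What remains is to find the rate of deterioration.

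In this paper we study the action behind learning on point clouds, multisets and graphs. The group $S_n$ permutes the entries of $x=(x_1,\dots,x_n)\in(\R^m)^n$, and the quotient metric is
\begin{equation}
W(x,x')=\min_{\pi\in S_n}\Big(\sum_{i=1}^n|x_i-x'_{\pi(i)}|^2\Big)^{1/2}.
\end{equation}
This is $\sqrt n$ times the quadratic Wasserstein distance between the empirical measures. For $m=1$ sorting is an isometric embedding. For $m\ge3$ the distortion must tend to infinity with $n$, by the work of Andoni, Naor and Neiman \cite{ANN}; see \cite[Proposition 30]{BDMQV}. Dym, Wellershoff, Tsoukanis, Levy and Balan \cite{DWTLB} achieve distortion $O(n^2)$ by sorting projections, and they prove that this method cannot do better than the order $\sqrt n$. We show that the true growth is slower than every power of $n$.

\begin{theorem}\label{main}
There is an absolute constant $C$ with the following property. For all $n\ge3$ and $m\ge1$ there is an $S_n$-invariant map $\Phi$ from $(\R^m)^n$ to a Hilbert space such that
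\[
D_n^{-1}\,W(x,x')\le\|\Phi(x)-\Phi(x')\|\le W(x,x'),\qquad D_n=e^{C\sqrt{\log n\log\log n}},
\]
for every $x,x'\in(\R^m)^n$.
\end{theorem}

The target here is infinite dimensional. Corollary \ref{few} shows that $O(mn\log(n/\eps))$ real measurements suffice for clouds in the unit ball that are at least $\eps$ apart.

\vskip.2in
\noindent{\bf Constructing measurements that adapt to the cloud}
\vskip.1in

Write $\mu_x=\sum_i\delta_{x_i}$. Let $\mathbf e$ be a curve in the unit sphere of a Hilbert space with $\langle\mathbf e(s),\mathbf e(t)\rangle=e^{-(s-t)^2}$; translates of a Gaussian in $L^2(\R)$ give such a curve. Our basic measurements are
\begin{equation}\label{basic}
x\longmapsto\sqrt{\Lambda_x(u)}\;\mathbf e\big(\mu_x(u)\big),
\end{equation}
where $u$ is a fixed test function and $\Lambda_x(u)\ge0$ is an invariant weight.

To see the role of the weight, take two tight clusters of $n/2$ points at distance $R$. Moving one point across has cost $R$. A histogram that is normalized to be stable under motion of all the points changes by only about $R/\sqrt n$. The measurement $R\,\mathbf e(\mu_x(u))$, with $u=1$ near one cluster and $u=0$ near the other, sees the full cost. However, it is stable only while few points lie where $u$ varies. So it has to be switched on for some clouds and off for others.

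A general cloud has clusters, thin bridges and bottlenecks at all scales. We deal with them in three steps.
\begin{itemize}
\item We attach to $x$ a decreasing sequence of conformal metrics in which the bottlenecks are long. Any optimal transport potential is Lipschitz for these metrics outside exceptional sets of small weight.
\item For each metric we expand measures in dipoles. The coefficients are given by test functions that depend on $x$, so they cannot be used in \eqref{basic}.
\item We replace each of these test functions by an unbiased random sum of functions from the previous level. The law of the resulting branching process is the weight $\Lambda_x$.
\end{itemize}
With branching number $K$ there are $O(\log n/\log K)$ levels. Each level loses a power of $\log n$, and a power of $K$ is lost once. Balancing these losses gives $D_n$.

The paper is organized as follows. Section \ref{background} discusses earlier work and collects two tools. Section \ref{results} constructs the measurements for clouds in a cube, up to an additive error. Section \ref{applications} deduces Theorem \ref{main} and two corollaries. Section \ref{remarks} lists open questions.

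\section{Background}\label{background}

\subsection{Bi-Lipschitz invariants}

The general theory is developed in \cite{CIM,BDMQV}. We use one fact from it: $c_2$ of a metric space is the supremum of $c_2$ over its finite subsets \cite[Proposition 31]{CIM}. Max filtering gives distortion $O(|G|^{5/2}\sqrt{\log|G|})$ for every finite group \cite{MQ}, which is superexponential for $S_n$. Sorted projections were proposed in \cite{BHS} and analyzed in \cite{DWTLB}. Anderson \cite{And} uses random projections to show that the distortion of clouds stabilizes as $m\to\infty$. For translations, Das and Rosendal \cite{DR} prove that $\ell^2(\Z)/\Z$ has no bi-Lipschitz embedding in Hilbert space.

Several of our ingredients come from other problems. Multiscale histograms embed the Wasserstein metric with \emph{linear} cost in $\ell_1$ \cite{Cha,IT}. Proposition \ref{metrics} is a variational version, stable under perturbation, of the length-constrained expander decompositions of Haeupler, R\"acke and Ghaffari \cite{HRG}, who also use exponential distance weights. The expansion by products of partitions of unity at consecutive scales is taken from oblivious routing \cite{RGHZL}. Square roots of densities were used to embed flat tori in \cite{HR}, and the form of \eqref{basic} was suggested by embeddings of Heisenberg groups through their unitary representations \cite{LN}. The balance that produces $D_n$ also appears in the embedding of edit distance by Ostrovsky and Rabani \cite{OR}. Section \ref{applications} uses projections to very low dimension \cite{Mat} and the convex clustering map \cite{HJBV}.

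\subsection{Transport potentials}

\begin{lemma}\label{potential}
Let $x,x'\in(\R^d)^n$ satisfy $W(x,x')=\|x-x'\|$. There is a function $U$ on $\R^d$ with $1$-Lipschitz gradient such that
\[
(\mu_{x'}-\mu_x)(U)\ge\tfrac14W(x,x')^2,\qquad |\nabla U(x_i)|,\ |\nabla U(x_i')|\le|x_i-x_i'|.
\]
\end{lemma}

\begin{proof}
The pairs $(x_i,x_i')$ are cyclically monotone, so $x_i'\in\partial\phi(x_i)$ for a closed convex function $\phi$ \cite[Theorem 24.8]{Roc}. The Moreau envelope $\tilde\phi(z)=\min_y(\phi(y)+|z-y|^2/2)$ is differentiable, the map $2\nabla\tilde\phi-\mathrm{id}$ is $1$-Lipschitz, and $\nabla\tilde\phi(x_i+x_i')=x_i'$. Put $U(z)=\frac12\tilde\phi(2z)-\frac12|z|^2$. Its gradient is $1$-Lipschitz and equals $(x_i'-x_i)/2$ at $(x_i+x_i')/2$. This gives the gradient bounds. Integrating along the segment gives $U(x_i')-U(x_i)\ge|x_i'-x_i|^2/4$.
\end{proof}

\subsection{Fisher information}

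Measures on finite sets are row vectors, and $|q|$ is the mass of a nonnegative measure $q$. The measures and matrices in our construction will be Lipschitz functions of the cloud. We move the cloud along a segment $x+tv$ with $\sum_i|v_i|^2=1$, and a dot denotes $d/dt$. Estimates involving dots are meant for every segment and almost every $t$. For $q\ge0$ set
\[
I(q)=\sum_{a:\,q(a)>0}\frac{\dot q(a)^2}{q(a)} .
\]
For a matrix $T\ge0$ let $(q\otimes T)(a,a')=q(a)T(a,a')$. We use three elementary facts.
\begin{itemize}
\item[(F1)] $I$ is homogeneous of degree one and subadditive, and it does not increase when entries are merged.
\item[(F2)] If $T$ is stochastic, then $I(q\otimes T)=I(q)+\sum_aq(a)I(T(a,\cdot))$. If the row sums of $T$ are at most $A$ on the support of $q$, then $I(q\otimes T)\le2AI(q)+2\sum_aq(a)I(T(a,\cdot))$.
\item[(F3)] The map $x\mapsto\sqrt q$ is $L$-Lipschitz into $\ell^2$ if and only if $I(q)\le4L^2$.
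\end{itemize}
The first is the Cauchy--Schwarz inequality and the second is the product rule. For the third, differentiate $\sqrt{q+\eps}$ and let $\eps\to0$.

\section{Main results}\label{results}

In this section $n$ is larger than an absolute constant. Put $\lambda=\sqrt{\log n\log\log n}$. The letter $C$ denotes absolute constants, and
\[
a\preceq b\quad\text{means}\quad a\le e^{C\lambda}b.
\]
Let $d=\lceil\sqrt{\log n}\,\rceil$, let $\Delta\in[n^6,2n^6)$ be a power of two, and set
\[
\Omega=[0,\Delta]^d,\qquad V=\Omega\cap\Z^d,\qquad \ell=\log|V|\le\log^2n.
\]
Let $K=2^{\lceil\lambda\rceil}$ and $h_j=K^{j-1}$. Let $N$ be least with $h_N\ge\Delta^3$, and let $\cS$ be the set of powers of two in $[h_0,h_N]$. Then $|\cS|=O(\log n)$ and $N=O(\log n/\lambda)$, so
\begin{equation}\label{budget}
K,\quad C^d,\quad n^{2/d},\quad(\log n)^{CN}\quad\text{are all}\quad\preceq1.
\end{equation}

\begin{theorem}\label{cube}
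There is an $S_n$-invariant map $F$ from $\Omega^n$ to a Hilbert space such that
\[
\|F(x)-F(x')\|^2\preceq W(x,x')^2\preceq\|F(x)-F(x')\|^2+n .
\]
\end{theorem}

\subsection{A multiscale graph}

Let $\kappa(t)=\cos^2(\pi t/2)$ for $|t|\le1$ and $\kappa(t)=0$ otherwise. For $r\in\{1,2,4,\dots,\Delta\}$ and $c\in V_r=\Omega\cap r\Z^d$ put $\kappa_{r,c}(y)=\prod_l\kappa((y_l-c_l)/r)$. Also put $V_{2\Delta}=\{0\}$ and $\kappa_{2\Delta,0}=1$. For each $r$ these functions form a $C^1$ partition of unity on $\Omega$.

An \emph{edge} is a triple $e=(r,c,c')$ with $r\le\Delta$, $c\in V_r$ and $c'\in V_{2r}$, such that $\kappa_e=\kappa_{r,c}\kappa_{2r,c'}$ does not vanish identically on $\Omega$. We write $r_e,c_e,c'_e$ for its entries, $E$ for the set of edges, and $\partial e=\delta_c-\delta_{c'}$. Then $|c-c'|_\infty\le2r$ and $|\nabla\kappa_e|\preceq1/r$. Telescoping gives
\begin{equation}\label{telescope}
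\sum_{e:\,r_e\ge r}\kappa_e(y)\,\partial e=\sum_{c\in V_r}\kappa_{r,c}(y)\delta_c-\delta_0 .
\end{equation}

Let $\psi_e(y)=\min\{1,(2-|y-c_e|_\infty/(2r_e))_+\}^2$. This function is $1$ when $|y-c_e|_\infty\le2r_e$ and $0$ when $|y-c_e|_\infty\ge4r_e$. Each point lies in the supports of $\preceq1$ of the functions $\psi_e$, a fact we use repeatedly. Define
\[
\nu_e(x)=\mu_x(\psi_e)+\frac1{\Delta^2|V|}\sum_{z\in V}\psi_e(z),\qquad w_e=r_e^2\nu_e .
\]
The second term keeps $w_e$ positive and contributes $\preceq1$ to $|w|$. Since $\sqrt{\psi_e}$ is $1/(2r_e)$-Lipschitz, (F1) gives $I(w)\preceq1$. Also $|w|\preceq n\Delta^2$. All weights, metrics and matrices constructed below depend on $x$ only through $w(x)$, so they are $S_n$-invariant.

For $\eta\in[0,1]^E$ define a conformal factor, a metric and an energy by
\[
\sigma_\eta=1+\sum_er_e\eta_e\kappa_e,\qquad\rho_\eta(y,z)=\inf\int\sigma_\eta\,ds,\qquad\cE(\eta)=\sum_ew_e\eta_e^2 .
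\]
The infimum is over paths in $\Omega$ from $y$ to $z$. Thus $\rho_\eta(y,z)$ is concave and nondecreasing in $\eta$. We have $1\le\sigma_\eta\le2\Delta$, and $\sigma_\eta$ has Lipschitz constant $\preceq1$. Hence we can fix $1\le M\preceq1$ so that the linear functions
\[
\zeta_e(\eta)=\frac1{Mr_e}\sum_{e':\,r_{e'}\ge4r_e}r_{e'}\eta_{e'}\kappa_{e'}(c_e)
\]
satisfy
\begin{equation}\label{zeta}
\Big|\zeta_e(\eta)-\frac{\sigma_\eta(y)}{Mr_e}\Big|\le1\qquad\text{for }y\in\Omega\text{ with }|y-c_e|_\infty\le2r_e .
\end{equation}
If $r_{e'}\ge4r_e$ and $\kappa_{e'}(c_e)>0$, then $\psi_{e'}=1$ on the support of $\psi_e$. So for fixed $e'$ the sum of $\nu_e$ over all such $e$ is $\preceq\nu_{e'}$. The Cauchy--Schwarz inequality now yields
\begin{equation}\label{zetaenergy}
\sum_ew_e\zeta_e(\eta)^2\preceq\cE(\eta)\qquad\text{for all }\eta\in\R^E .
\end{equation}

\subsection{Metrics adapted to a cloud}

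For $\tau\in\cS$ and $y\in V$ define a number in $[1,|V|]$ and a unit vector in $\ell^2(V)$ by
\[
Z^\eta_\tau(y)=\sum_{z\in V}e^{-\rho_\eta(y,z)/\tau},\qquad g^\eta_{\tau,y}(z)=\Big(\frac{e^{-\rho_\eta(y,z)/\tau}}{Z^\eta_\tau(y)}\Big)^{1/2}.
\]
The triangle inequality gives the pointwise bound
\begin{equation}\label{harnack}
g^\eta_{\tau,y}\le e^{\rho_\eta(y,z)/\tau}g^\eta_{\tau,z}.
\end{equation}

Given $\eta^1\ge\dots\ge\eta^N$ in $[0,1]^E$, write $\sigma_k,\rho_k,\zeta^k,g^k$ for the objects attached to $\eta^k$. Put $\chi^k_e=1$ if $k=0$ or $r_e=1$, and $\chi_e^k=\min\{1,\zeta^k_e\}^2$ otherwise. Define positive measures on $V$ by
\begin{equation}\label{pk}
p_k=\frac{p_{k-1}}K+\sum_ew_e\chi^k_e(\delta_{c_e}+\delta_{c'_e})\quad(0\le k\le N),\qquad p_{-1}=0 .
\end{equation}

\begin{proposition}\label{metrics}
One can choose $\eta^1\ge\dots\ge\eta^N$ as Lipschitz functions of $x$ so that the following hold for $1\le k\le N$.
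\begin{itemize}
\item[(a)] $I(p_k)+\sum_ew_e(\dot\zeta^k_e)^2+\sum_{\tau,y}p_k(y)\|\dot g^k_{\tau,y}\|^2\preceq1$.
\item[(b)] $|p_N|\preceq n$.
\item[(c)] For each $\eta^*\in[0,1]^E$ there is $B_k\subseteq V$ such that $p_k(B_k)\preceq\cE(\eta^*)$ and $\rho_{\eta^*}\le C\ell\rho_k$ on $V\setminus B_k$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $0<\theta<1$. Until $\theta$ is fixed, implied constants do not depend on it. Given $x$ and an arbitrary tuple $p=(p_1,\dots,p_N)$ of nonnegative measures on $V$, minimize
\[
J(\eta)=\sum_{k=1}^N\Big[\cE(\eta^k)+\theta\sum_{\tau\in\cS}\sum_{y\in V}p_k(y)\big(1+\log Z^{\eta^k}_\tau(y)\big)^2\Big]
\]
over the convex set $1\ge\eta^1\ge\dots\ge\eta^N\ge0$. Concavity of $\rho_\eta$ gives
\begin{equation}\label{logconvex}
Z^{(\eta+\eta')/2}_\tau(y)\le\big(Z^\eta_\tau(y)Z^{\eta'}_\tau(y)\big)^{1/2}\langle g^\eta_{\tau,y},g^{\eta'}_{\tau,y}\rangle .
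\end{equation}
So $J=\sum_jq_j\phi_j^2$, where each $\phi_j$ is a convex function with values in $[0,1+\ell]$ that does not depend on $(x,p)$, and each $q_j$ is some $w_e$ or some $\theta p_k(y)$. The minimizer is unique because $w>0$.

\emph{Stability.} Let $\eta,\eta'$ be the minimizers for $(x,p)$ and $(x',p')$, with coefficients $q,q'$. Write $\phi_j(\eta)=a_j+b_j$, $\phi_j(\eta')=a_j-b_j$ and $\phi_j(\frac{\eta+\eta'}2)=a_j-\eps_j$. Then $0\le\eps_j\le a_j$, so $(a_j-\eps_j)^2\le a_j^2-a_j\eps_j$. Compare each minimizer with the midpoint and add the two inequalities:
\[
\sum_j(q_j+q_j')(b_j^2+a_j\eps_j)\le2\sum_j(q_j'-q_j)a_jb_j .
\]
Applying Cauchy--Schwarz on the right shows that the left side is at most $8(1+\ell)^2\|\sqrt q-\sqrt{q'}\|^2$. For the terms involving $Z$ we have $a_j\ge1$, and \eqref{logconvex} gives $\eps_j\ge\frac12\|g-g'\|^2$. Therefore
\begin{equation}\label{stable}
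\begin{split}
\sum_k\cE(\eta^k-\eta'^k)+\theta\sum_{k,\tau,y}p_k(y)&\|g^k_{\tau,y}-g'^k_{\tau,y}\|^2\\
&\preceq\|\sqrt w-\sqrt{w'}\|^2+\theta\|\sqrt p-\sqrt{p'}\|^2 .
\end{split}
\end{equation}

\emph{Fixed point.} Let $\Gamma_x(p)$ be the tuple that \eqref{pk} assigns to the minimizer. The quantity $\|\sqrt q-\sqrt{q'}\|^2$ is subadditive in the pair $(q,q')$, and $\sqrt{\chi^k_e}$ is $1$-Lipschitz in $\zeta^k_e$. So \eqref{zetaenergy} and \eqref{stable} give
\[
\big\|\sqrt{\Gamma_x(p)}-\sqrt{\Gamma_{x'}(p')}\big\|^2\le e^{C\lambda}\big(\|\sqrt w-\sqrt{w'}\|^2+\theta\|\sqrt p-\sqrt{p'}\|^2\big).
\]
Take $\theta=e^{-C'\lambda}$, with $C'$ an absolute constant large enough for this step and the next. Then $\Gamma_x$ contracts the complete metric $\|\sqrt p-\sqrt{p'}\|$ by a factor $1/2$. Let $p(x)$ be its fixed point and $\eta(x)$ the corresponding minimizer. These satisfy \eqref{pk}, and $\|\sqrt{p(x)}-\sqrt{p(x')}\|\preceq\|\sqrt w-\sqrt{w'}\|$. Now (a) follows from \eqref{stable}, \eqref{zetaenergy} and $I(w)\preceq1$.

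\emph{Proof of} (b). Let $s_k=\sum_{j\ge k}|p_j|$. Replacing $\eta^j$ by $0$ for all $j\ge k$ cannot decrease $J$, so $\sum_{j\ge k}\cE(\eta^j)\le\theta|\cS|(1+\ell)^2s_k$. Edges with $r_e=1$ have total weight $\preceq n$. By \eqref{pk}, \eqref{zetaenergy} and the choice of $\theta$,
\[
s_k\le s_{k-1}/K+s_k/2+e^{C\lambda}n .
\]
Since $s_0\preceq n\Delta^2$ and $(K/2)^N\ge\Delta^2$, we obtain $s_N\preceq n$.

\emph{Proof of} (c). Replace every $\eta^j$ by $\max\{\eta^j,\eta^*\}$. The total energy grows by at most $N\cE(\eta^*)$, and none of the numbers $Z$ increases. Let $B_k$ be the set of $y$ for which some $Z^{\eta^k}_\tau(y)$ drops below $9/10$ of its value. Minimality gives $\theta p_k(B_k)\le CN\cE(\eta^*)$.

Let $\rho^*\ge\rho_{\eta^*}$ be the metric of $\max\{\eta^k,\eta^*\}$. Take distinct $y,z\in V\setminus B_k$, and take $\tau\in\cS$ between $10\rho_k(y,z)$ and $20\rho_k(y,z)$. Choose $s\in V$ at random with law $(g^k_{\tau,y})^2$. The variable $e^{-(\rho^*(y,s)-\rho_k(y,s))/\tau}$ is at most $1$ and has mean at least $9/10$. So it is below $1/2$ with probability at most $1/5$. By \eqref{harnack}, the same variable with $z$ in place of $y$ is below $1/2$ with probability at most $e^{1/5}/5<1/4$. Also $\rho_k(y,s)>\tau\log(4|V|)$ with probability at most $1/4$. For an $s$ avoiding these three events,
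\[
\rho^*(y,z)\le\rho_k(y,s)+\rho_k(z,s)+2\tau\log2\le C\ell\rho_k(y,z).\qedhere
\]
\end{proof}

\subsection{Stable expansions in dipoles}

In this subsection we fix $1\le k\le N$ and write $p=p_k$, $\rho=\rho_k$ and $g=g^k$.

\begin{lemma}\label{kernels}
For $\tau\in\cS$ there are a stochastic matrix $Q_\tau$ and a substochastic matrix $\bar Q_\tau$ on $V$, supported on pairs at $\rho$-distance at most $4\ell\tau$, such that $Q_\tau\le(1+\frac1n)\bar Q_\tau$, $p\bar Q_\tau\le p$, and
\begin{gather}
|Q_\tau(y,\cdot)-Q_\tau(z,\cdot)|\le C\,\frac{\rho(y,z)}\tau\big(\bar Q_\tau(y,\cdot)+\bar Q_\tau(z,\cdot)\big),\label{Qlip}\\
\sum_yp(y)\big[I(Q_\tau(y,\cdot))+I(\bar Q_\tau(y,\cdot))\big]\preceq1.\label{Qfisher}
\end{gather}
Moreover, $Q_{h_0}$ is the identity, and all rows of $Q_{h_N}$ are equal.
\end{lemma}

\begin{proof}
For $\tau=h_N$, let every row of both matrices be $p/|p|$; then \eqref{Qfisher} follows from (F2). For $\tau<h_N$ put $f_y=(g_{\tau,y}-2/|V|)_+$ and $\bar f_y=(g_{\tau,y}-1/|V|)_+$, and define
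\[
H(s,z)=\frac{p(z)\bar f_z(s)^2}{\sum_yp(y)\bar f_y(s)^2},
\]
\[
Q_\tau(y,\cdot)=\sum_s\frac{f_y(s)^2}{\|f_y\|^2}H(s,\cdot),\qquad\bar Q_\tau(y,\cdot)=\sum_s\bar f_y(s)^2H(s,\cdot).
\]
The denominator of $H$ is positive because $g_{\tau,s}(s)\ge|V|^{-1/2}$. We have $\|f_y\|\ge1-2|V|^{-1/2}$, which compares $Q_\tau$ with $\bar Q_\tau$. Also $(p\bar Q_\tau)(z)=p(z)\|\bar f_z\|^2\le p(z)$. If $\bar f_y(s)>0$ then $\rho(y,s)<2\ell\tau$. This gives the claim on supports, and it shows that $Q_{h_0}$ is the identity, since $4\ell h_0<1$.

We have $g_{\tau,y}\le2\bar f_y$ wherever $f_y>0$. So \eqref{harnack} gives $|f_y-f_z|\le2\tau^{-1}\rho(y,z)\max\{\bar f_y,\bar f_z\}$, which implies \eqref{Qlip}.

By Proposition \ref{metrics}(a) and (F2), the measure $p(y)\bar f_y(s)^2$ on $V\times V$ has Fisher information $\preceq1$. Conditioning it on $s$ and using (F2) gives $\sum_{y,s}p(y)\bar f_y(s)^2I(H(s,\cdot))\preceq1$. Applying (F1) and (F2) to the formulas for $Q_\tau$ and $\bar Q_\tau$ now proves \eqref{Qfisher}.
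\end{proof}

\begin{definition}
A \emph{dipole} is a triple $a=(\tau,y,z)\in\cS\times V\times V$. Its scale is $\tau$ and its length is $\rho(y,z)$. It is \emph{short} (at level $k$) if its length is at most $40\ell\tau$. For a nonnegative measure $\pi$ on dipoles we set
\[
\load(\pi)=\sum_{\tau,y,z}\pi(\tau,y,z)(\delta_y+\delta_z).
\]
\end{definition}

To the dipole $a=(\tau,y,z)$ we attach the signed measure
\[
\beta_a=\tau^{\gamma-1}(\delta_y-\delta_z),\qquad\text{where }K^\gamma=C_0\ell .
\]
The absolute constant $C_0$ is fixed in the next proof. We have $0<\gamma<1$, and $h_N^\gamma\preceq1$ by \eqref{budget}.

\begin{proposition}\label{routing}
There are linear functionals $\varphi_a$ on the signed measures of total mass zero on $V$, matrices $T^+,T^-$ indexed by dipoles, and a number $1\le A\le(\log n)^C$, such that the following hold with $T=T^++T^-$.
\begin{itemize}
\item[(a)] Every $b$ of total mass zero equals $\sum_a\varphi_a(b)\beta_a$.
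\item[(b)] If $a$ is short, then the rows $T^\pm(a,\cdot)$ are nonnegative and supported on short dipoles, $|T(a,\cdot)|\le A$, and $T^+(a,a')-T^-(a,a')=\varphi_{a'}(\beta_a)$.
\item[(c)] If $\pi\ge0$ is supported on short dipoles and $\load(\pi)\le p$, then $\load(\pi T)\le Ap$ and $\sum_a\pi(a)I(T^\pm(a,\cdot))\preceq1$.
\end{itemize}
\end{proposition}

\begin{proof}
Put $P_j=Q_{h_0}Q_{h_1}\cdots Q_{h_j}$ and $G_\tau(y;s,s')=Q_{\tau/2}(y,s)Q_\tau(y,s')$. If $b$ has total mass zero, then $bP_0=b$ and $bP_N=0$. Hence
\[
b=\sum_{j<N}bP_j(\mathrm{Id}-Q_{h_{j+1}})=\sum_{j<N}\ \sum_{h_0<\tau\le h_{j+1}}bP_j(Q_{\tau/2}-Q_\tau).
\]
Thus (a) holds with
\[
\varphi_{(\tau,s,s')}(b)=\tau^{1-\gamma}\sum_{j<N:\ h_0<\tau\le h_{j+1}}(bP_jG_\tau)(s,s').
\]

We build $T^\pm$ from three kinds of steps. A step is a pair of matrices, a positive part and a negative part, whose rows are nonnegative on the dipoles to which it is applied. It has \emph{cost} $c$ if the sum of the two parts has row sums at most $c$ and sends measures of load at most $p$ to measures of load at most $cp$. In each step the input is $a=(\tau',y,z)$.

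(i) \emph{Transport.} Let $a$ be short and $h_i\le\tau'$. Then
\[
\beta_aP_i=\sum_{s,s'}P_i(y,s)P_i(z,s')\,\beta_{(\tau',s,s')}.
\]
These coefficients are the positive part, and the negative part is zero. The cost is $2$, because $pP_i\le2p$. The outputs have length at most $56\ell\tau'$.

(ii) \emph{Ascent.} Let $a$ have length at most $60\ell\tau'$, and let $h\in\cS$ satisfy $\tau'<h\le K\tau'$. Then
\[
\beta_aQ_h=\sum_sS(s)\beta_{(h,s,y)},\qquad S=(h/\tau')^{1-\gamma}\big(Q_h(y,\cdot)-Q_h(z,\cdot)\big).
\]
By \eqref{Qlip}, $|S|\le R:=C\ell(\tau'/h)^\gamma(\bar Q_h(y,\cdot)+\bar Q_h(z,\cdot))$. We take $R\pm S/2$ as the two parts. Since $p\bar Q_h\le p$, the cost is $C_0\ell(\tau'/h)^\gamma$ for an absolute constant $C_0$. This fixes $C_0$, and the cost is $1$ when $h=K\tau'$. The outputs have length at most $4\ell h+60\ell\tau'\le34\ell h$.

(iii) \emph{Output.} Let $a$ have length at most $60\ell\tau'$, and let $h_0<\tau\le K\tau'$. We regard
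\[
S=\tau^{1-\gamma}\beta_aG_\tau=(\tau/\tau')^{1-\gamma}\big(G_\tau(y;\cdot)-G_\tau(z;\cdot)\big)
\]
as a signed measure on dipoles of scale $\tau$. If $\tau\le\tau'$, the two terms on the right are the two parts. If $\tau>\tau'$, we use $R\pm S/2$ with
\[
R(s,s')=C\ell\big(\bar Q_{\tau/2}(y,s)+\bar Q_{\tau/2}(z,s)\big)\big(\bar Q_\tau(y,s')+\bar Q_\tau(z,s')\big),
\]
which dominates $|S|$ by \eqref{Qlip}. In both cases the cost is $C\ell$ and the outputs have length at most $36\ell\tau$, so they are short.

Each step satisfies the Fisher information bound in (c). For (i) this follows from (F1), (F2), \eqref{Qfisher} and $pP_i\le2p$. For (iii) with $\tau\le\tau'$ it follows from (F2) and \eqref{Qfisher}. In the remaining cases $R\pm S/2\ge R/2$ is a linear combination, with fixed coefficients of size $\preceq1$, of boundedly many nonnegative arrays. Each array is $\preceq R$, and each is a row of a matrix from Lemma \ref{kernels} or a tensor product of two such rows. So $I(R\pm S/2)$ is $\preceq$ the sum of the Fisher informations of these rows, and \eqref{Qfisher} applies.

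Now fix $j$, $\tau$ and the scale $\tau'$ of a short dipole $a$. Let $i\le j$ be largest with $h_i\le\tau'$. Apply (i) with $P_i$, then (ii) with $h_{i+1},\dots,h_j$, and then (iii). Signs multiply under composition. The difference of the two parts of the composite is $\tau^{1-\gamma}\beta_aP_jG_\tau$. Every ascent after the first has cost $1$, so the composite has cost $C\ell^2$. There are at most $N+2$ steps, so (F1) and (F2) give the Fisher information bound for the composite with an extra factor of at most $(C\ell)^{N+2}\preceq1$. Summing over the $O(\log^3n)$ choices of $(j,\tau,\tau')$ gives $T^\pm$.
\end{proof}

\subsection{Fixed test functions with Lipschitz weights}

Put $\alpha^0_e=0$, and $\alpha^k_e=\kappa((\zeta^k_e-5)_+)$ for $1\le k\le N$. So $\alpha_e^k=1$ if $\zeta_e^k\le5$, and $\alpha_e^k=0$ if $\zeta_e^k\ge6$. The numbers $\alpha^k_e$ are nondecreasing in $k$, and both $\sqrt{\alpha^k_e}$ and $\sqrt{1-\alpha^k_e}$ are $C$-Lipschitz in $\zeta^k_e$.

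To the edge $e$ we attach the dipole $a_e=(\tau_e,c_e,c'_e)$, where $\tau_e$ is the least power of two that is at least $Mr_e^2$. Then $\partial e=t_e\beta_{a_e}$ with $t_e=\tau_e^{1-\gamma}\preceq r_e^2$. By \eqref{zeta},
\begin{equation}\label{alive}
\alpha^k_e>0\ \Rightarrow\ a_e\text{ is short at level }k,\qquad\qquad\alpha^k_e<1\ \Rightarrow\ \chi^k_e=1 .
\end{equation}

\begin{definition}
A \emph{system} is a finite set of indices $\omega$. Each index carries a $C^1$ function $u_\omega$ on $\Omega$, a dipole $a_\omega$, and a weight $\Lambda_x(\omega)\ge0$. The weight is Lipschitz in $x$, while $u_\omega$ and $a_\omega$ do not depend on $x$. The load of the system is the load of the image of $\Lambda_x$ under $\omega\mapsto a_\omega$.
\end{definition}

For a second cloud $x'$ we write $b=\mu_{x'}-\mu_x$, and we set
\[
\cB(\Lambda)=\sum_\omega\Lambda_x(\omega)\dot\mu(u_\omega)^2,\qquad\cT(\Lambda)=\sum_\omega\Lambda_x(\omega)\big(|b(u_\omega)|-1\big)_+,
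\]
where $\dot\mu(u)=\sum_i\nabla u(x_i)\cdot v_i$.

\begin{proposition}\label{systems}
There are systems $\Lambda^1,\dots,\Lambda^N$ such that $\Lambda^k_x$ charges only dipoles that are short at level $k$, and the following hold for all $x,x'\in\Omega^n$.
\begin{itemize}
\item[(a)] $\sum_\omega\Lambda^k_x(\omega)u_\omega(y)\beta_{a_\omega}=\sum_e\alpha^k_e\kappa_e(y)\,\partial e$ for every $y\in\Omega$.
\item[(b)] $\load(\Lambda^k)\preceq p_k$, $I(\Lambda^k)\preceq1$ and $\cB(\Lambda^k)\preceq1$.
\item[(c)] $\cT(\Lambda^k)\preceq\cD:=\|\sqrt{w(x)}-\sqrt{w(x')}\|^2+\sum_{j}\Lambda^j_x\{\omega:|b(u_\omega)|>1\}$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $\Lambda^0$ be empty. We pass from $\Lambda^{k-1}$ to $\Lambda^k$ in three operations. Since $\rho_k\le\rho_{k-1}$, dipoles that were short stay short.

\emph{Enlarging.} Write $\alpha^k_e-\alpha^{k-1}_e=\alpha^+_e-\alpha^-_e$, where $\alpha^+_e=\alpha^k_e(1-\alpha_e^{k-1})$ and $\alpha^-_e=\alpha_e^{k-1}(1-\alpha^k_e)$. For each edge $e$, each $q\in2^{\Z}$ and each sign, add an index with
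\[
\text{function }\pm\kappa_e/q,\qquad\text{dipole }a_e,\qquad\text{weight }t_e\,q\,\kappa\big(\log_2(q/(4\nu_e))\big)\,\alpha^\pm_e .
\]
The weight vanishes unless $2\nu_e<q<8\nu_e$, so finitely many $q$ suffice. For each $e$ also add a \emph{blank} index with function $0$, dipole $a_e$ and weight $w_e\chi^k_e\alpha^k_e$. The integer translates of $\kappa$ sum to one, so the enlarged system satisfies (a).

If $\alpha_e^\pm>0$, then $\alpha^k_e>0$ and $\alpha_e^{k-1}<1$. By \eqref{alive}, the added indices charge only short dipoles, and their load is $\preceq p_{k-1}+p_k\preceq p_k$. Their Fisher information is $\preceq I(w)+\sum_{j,e}w_e(\dot\zeta^j_e)^2\preceq1$. Their contribution to $\cB$ is
\[
\preceq\sum_e\frac{r_e^2\,\dot\mu(\kappa_e)^2}{\nu_e}\preceq\sum_e\ \sum_{i:\,\psi_e(x_i)=1}|v_i|^2\preceq1 .
\]
Finally, $|b(\kappa_e)|\le\max\{\nu_e(x),\nu_e(x')\}\le2\nu_e(x)+2(\sqrt{\nu_e(x')}-\sqrt{\nu_e(x)})^2$. As $q>2\nu_e(x)$, their contribution to $\cT$ is $\preceq\cD$.

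\emph{Routing.} Replace each index $\omega$ by the indices $(\omega,a,\pm)$, with function $\pm u_\omega$, dipole $a$ and weight $\Lambda(\omega)T^\pm(a_\omega,a)$. Call the result $\hat\Lambda$. By Proposition \ref{routing}, it satisfies (a) and charges only short dipoles. The quantities $\cB$ and $\cT$ are multiplied by at most $A$.

Let $\pi(a)$ be the total weight in $\hat\Lambda$ of the indices with dipole $a$. Let $f(a)$ be the sum of $\hat\Lambda(\omega)\dot\mu(u_\omega)$ over the same indices. We claim that
\begin{equation}\label{bessel}
\sum_af(a)^2/\pi(a)\preceq1,
\end{equation}
with a constant that does not involve the previous levels. Differentiate (a) for the enlarged system in the variable $y$ alone, at $y=x_i$ in the direction $v_i$, and sum over $i$. With Proposition \ref{routing}(b) this gives
\[
f(a)=\varphi_a(\xi),\qquad\xi=\sum_e\alpha^k_e\,\dot\mu(\kappa_e)\,\partial e .
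\]
Fix $i$, and let $r$ be the least of $1,2,4,\dots,\Delta$ with $\sigma_k(x_i)\le4Mr$. Consider the edges with $\psi_e(x_i)=1$. By \eqref{zeta}, those with $r_e\ge r$ have $\alpha^k_e=1$, and those with $r_e\le r$ have $\chi^k_e=1$. By \eqref{telescope}, the contribution of $x_i$ to $\xi$ through edges with $r_e\ge r$ is
\[
\sum_{c\in V_r}(\nabla\kappa_{r,c}(x_i)\cdot v_i)\delta_c=\sum_{c\in V_r,\,c'\in V_{2r}}(\nabla\kappa_{r,c}(x_i)\cdot v_i)\,\kappa_{2r,c'}(x_i)(\delta_c-\delta_{c'}).
\]
The right side involves only edges with $r_e=r$. Adding the edges with $r_e<r$ and summing over $i$, we obtain
\[
\xi=\sum_e\xi_e\,\partial e,\qquad|\xi_e|\preceq\frac{\alpha^k_e\chi^k_e}{r_e}\sum_{i:\,\psi_e(x_i)=1}|v_i| .
\]
So $|f(a)|\le\sum_et_e|\xi_e|T(a_e,a)$. The blank indices give $\pi(a)\ge\sum_ew_e\chi^k_e\alpha^k_eT(a_e,a)$. Two applications of Cauchy--Schwarz prove the claim:
\[
\sum_a\frac{f(a)^2}{\pi(a)}\le A\sum_e\frac{t_e^2\xi_e^2}{w_e\chi_e^k\alpha_e^k}\preceq\sum_e\ \sum_{i:\,\psi_e(x_i)=1}|v_i|^2\preceq1 .
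\]

\emph{Averaging.} The indices of $\Lambda^k$ are the $K$-tuples $(\omega_1,\dots,\omega_K)$ of indices of $\hat\Lambda$ that share a dipole $a$. Such a tuple has
\[
\text{function }u_{\omega_1}+\dots+u_{\omega_K},\qquad\text{dipole }a,\qquad\text{weight }\frac{\pi(a)}K\prod_{j=1}^K\frac{\hat\Lambda(\omega_j)}{\pi(a)} .
\]
The weight is defined to be zero if $\pi(a)=0$. It is Lipschitz, since its partial derivatives in $\hat\Lambda$ are bounded. Given $a$, the $\omega_j$ are independent samples. Hence (a) is preserved and the load is divided by $K$. By (F2) we have $I(\Lambda^k)\le I(\hat\Lambda)$. Expanding the square gives
\[
\cB(\Lambda^k)\le\cB(\hat\Lambda)+K\sum_af(a)^2/\pi(a).
\]
For real numbers $X_1,\dots,X_K$ with sum $X$ we have $(|X|-1)_+\le\sum_j(|X_j|-1)_++K\mathbf 1_{|X|>1}$. Therefore $\cT(\Lambda^k)\le\cT(\hat\Lambda)+K\cD$.

\emph{The recursion.} Let $L_k$ be least with $\load(\Lambda^k)\le L_kp_k/K$, and recall that $p_{k-1}/K\le p_k$. Write $I_k,\cB_k,\cT_k$ for the other three quantities. By the estimates above, Proposition \ref{routing}(c) and (F2), there is $M'\preceq1$, independent of $k$, such that
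\begin{align*}
L_k&\le A(L_{k-1}+M'),& I_k&\le2A(I_{k-1}+M')+M'(L_{k-1}+M'),\\
\cB_k&\le A(\cB_{k-1}+M')+M',&\cT_k&\le A(\cT_{k-1}+M'\cD)+K\cD .
\end{align*}
Since $(2A)^N\preceq1$ by \eqref{budget}, parts (b) and (c) follow.
\end{proof}

We can now define the map of Theorem \ref{cube}:
\[
F(x)=\sqrt{w(x)}\ \oplus\ \bigoplus_{k=1}^N\bigoplus_\omega\sqrt{\Lambda^k_x(\omega)}\;\mathbf e\big(\mu_x(u_\omega)\big).
\]
It is invariant, and it is Lipschitz by (F3). Since $\mathbf e'\perp\mathbf e$ and $\|\mathbf e'\|^2=2$,
\[
\|\dot F\|^2=\tfrac14I(w)+\sum_k\big(\tfrac14I(\Lambda^k)+2\cB(\Lambda^k)\big)\preceq1 .
\]
Integrating along the segment between two optimally labeled clouds proves the first inequality of Theorem \ref{cube}. The squared distance from $\mathbf e(s)$ to the line spanned by $\mathbf e(t)$ is $1-e^{-2(s-t)^2}$, so we also have
\begin{equation}\label{Dbound}
\cD\le2\|F(x)-F(x')\|^2 .
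\end{equation}

\subsection{The lower Lipschitz bound}

\begin{proof}[End of the proof of Theorem \ref{cube}]
Label $x'$ so that $W:=W(x,x')=\|x-x'\|$. All objects below are those attached to $x$, unless $x'$ is indicated. Let $0<\eps\le1/(100\sqrt d)$; implied constants will not depend on $\eps$. Let $U$ be $\eps$ times the function of Lemma \ref{potential}, and put $\Xi=\eps^2W^2+n+\cD$. We will show that
\begin{equation}\label{goal}
b(U)\preceq\Xi .
\end{equation}
Since $b(U)\ge\eps W^2/4$, taking $\eps=e^{-C\lambda}$ with $C$ large then gives $W^2\preceq n+\cD$, and \eqref{Dbound} finishes the proof.

The function $\sigma^*=|\nabla U|$ is $\eps$-Lipschitz and at most $\Delta$ on $\Omega$, and $(\mu_x+\mu_{x'})(\sigma^{*2})\le2\eps^2W^2$. Put $\eta^*_e=1$ if $\sigma^*(c_e)\ge r_e/4$, and $\eta^*_e=0$ otherwise. If $\eta_e^*=1$, then $\sigma^*\ge r_e/5$ on the support of $\psi_e$. Hence $\cE(\eta^*)\preceq\eps^2W^2+1\le\Xi$.

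Next we check that $\sigma^*\le\sigma_{\eta^*}$. If $\sigma^*(y)>1$, let $r$ be the power of two in $[\sigma^*(y),2\sigma^*(y))$. Every edge with $r_e=r$ and $\kappa_e(y)>0$ has $\eta^*_e=1$, so $\sigma_{\eta^*}(y)\ge r$. Thus $U$ is $1$-Lipschitz for $\rho_{\eta^*}$.

Let $B_k$ be the sets of Proposition \ref{metrics}(c). Extend $U$ from $V\setminus B_k$ to a function $U_k$ on $V$ that is $C\ell$-Lipschitz for $\rho_k$. Put $B_{N+1}=V$, $U_{N+1}=0$ and $\alpha_e^{N+1}=1$. Proposition \ref{metrics}(b),(c) and the inequality $p_{k-1}\le Kp_k$ give
\begin{equation}\label{smallsets}
p_k(B_k)\preceq\Xi\quad(1\le k\le N),\qquad p_{k-1}(B_k)\preceq\Xi\quad(1\le k\le N+1).
\end{equation}
Let $b_k=\sum_e\alpha^k_e\,b(\kappa_e)\,\partial e$, so that $b_0=0$. By \eqref{telescope}, $b_{N+1}(U)=b(\tilde U)$ with $\tilde U=\sum_cU(c)\kappa_{1,c}$. Since $|\tilde U-U|\preceq1+\sigma^{*2}$, we have $|b(U)-b_{N+1}(U)|\preceq\Xi$. Summation by parts gives
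\[
b_{N+1}(U)=\sum_{k=1}^Nb_k(U_k-U_{k+1})+\sum_{k=1}^{N+1}(b_k-b_{k-1})(U-U_k).
\]
It remains to bound each term.

The function $\phi=U_k-U_{k+1}$ is $C\ell$-Lipschitz for $\rho_k$ and vanishes off $B_k\cup B_{k+1}$. So $|\beta_a(\phi)|\le C\ell^2h_N^\gamma\preceq1$ for short $a$, and $\beta_a(\phi)=0$ unless $a$ has an endpoint in $B_k\cup B_{k+1}$. By Proposition \ref{systems} and \eqref{smallsets},
\[
|b_k(\phi)|=\Big|\sum_\omega\Lambda^k_x(\omega)b(u_\omega)\beta_{a_\omega}(\phi)\Big|\preceq\cT(\Lambda^k)+p_k(B_k\cup B_{k+1})\preceq\Xi .
\]

In the term $(b_k-b_{k-1})(U-U_k)$, only edges with $\alpha_e^k\ne\alpha_e^{k-1}$ and with an endpoint in $B_k$ contribute. Call this set $E_k$. By \eqref{alive}, these edges satisfy $\chi_e^{k-1}=1$ and $|\partial e(U_k)|\preceq r_e^2$. In particular $\sum_{e\in E_k}w_e\le p_{k-1}(B_k)\preceq\Xi$. Also $|\partial e(U)|\preceq r_e^2+\sigma^*(y)^2$ for every $y$ in the support of $\kappa_e$. Therefore
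\begin{align*}
|(b_k-b_{k-1})(U-U_k)|&\preceq\sum_{e\in E_k}(\mu_x+\mu_{x'})\big(\kappa_e\cdot(r_e^2+\sigma^{*2})\big)\\
&\preceq\sum_{e\in E_k}\big(w_e(x)+w_e(x')\big)+\eps^2W^2\preceq\Xi .
\end{align*}
The last step uses $w_e(x')\le2w_e(x)+2(\sqrt{w_e(x')}-\sqrt{w_e(x)})^2$. This proves \eqref{goal}.
\end{proof}

\section{Applications to point clouds}\label{applications}

We keep the notation of Section \ref{results}, and we first remove the restriction on the dimension.

\begin{lemma}\label{onescale}
Let $n$ be large. For every $m$ and every $s>0$ there is an invariant $1$-Lipschitz map $F_s$ from $(\R^m)^n$ to a Hilbert space such that
\[
\min\{W(x,x'),n^5s\}-s\preceq\|F_s(x)-F_s(x')\| .
\]
\end{lemma}

\begin{proof}
By scaling we may assume $s=n$. Define a random map $\Pi:\R^m\to\Omega$ by
\[
\Pi(z)_l=\dist\big(\langle X_l,z\rangle+\vartheta_l,\,2\Delta\Z\big),\qquad l=1,\dots,d.
\]
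Here the $X_l$ are standard Gaussian vectors, the $\vartheta_l$ are uniform in $[0,2\Delta]$, and all are independent. Clearly $\mathbb E|\Pi z-\Pi z'|^2\le d|z-z'|^2$.

If $|\Pi(z)_l-\Pi(z')_l|\le t$, then $\langle X_l,z-z'\rangle$ or $\langle X_l,z+z'\rangle+2\vartheta_l$ is within $t$ of $2\Delta\Z$. This has probability at most $Ct/\min\{|z-z'|,\Delta\}$. The $d$ coordinates are independent. By a union bound, with probability at least $1/2$ we have
\[
\min\{|x_i-x_j'|,\Delta\}\le Cn^{2/d}|\Pi x_i-\Pi x_j'|\qquad\text{for all }i,j .
\]
On this event $\min\{W(x,x'),\Delta\}\preceq W(\Pi x,\Pi x')$.

Regard $\tilde F(x)=F(\Pi x)$ as an element of the Hilbert space of square integrable random vectors. By Theorem \ref{cube}, $\tilde F$ has Lipschitz constant $\preceq1$, and
\[
\min\{W(x,x'),\Delta\}\le e^{C\lambda}\big(\|\tilde F(x)-\tilde F(x')\|+\sqrt n\big).
\]
Since $\Delta\ge n^6$ and $e^{C\lambda}\sqrt n\le n$, a multiple of $\tilde F$ has the required properties.
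\end{proof}

The maps $F_s$ cannot simply be added, because there are infinitely many scales. We first split the motion of a cloud into bands whose squared norms are summable.

\begin{proof}[Proof of Theorem \ref{main}]
Appending copies of one distant point preserves all distances in a finite family of clouds. So we may assume that $n$ is large. We may also assume that $m=d$. Indeed, let $\Phi$ work in dimension $d$ and let $X$ be a $d\times m$ Gaussian matrix. The argument of Lemma \ref{onescale}, without the folding, shows that the distortion of $x\mapsto\Phi(Xx)$ exceeds that of $\Phi$ by a factor $\preceq1$. Finally, it suffices to embed a finite set of orbits. We scale it so that distinct orbits are at distance at least $1$.

For $k\ge0$ let $t_k=n^{4k}$, and define $\Theta_k:\R^n\to\R^n$ by
\[
\Theta_k(a)=\operatorname*{argmin}_{z\in\R^n}\Big(\tfrac12\|z-a\|^2+t_k\sum_{i<j}|z_i-z_j|\Big).
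\]
This map commutes with permutations. Like every proximal map, it satisfies
\begin{equation}\label{firm}
\|\Theta_ka-\Theta_ka'\|^2+\|(a-\Theta_ka)-(a'-\Theta_ka')\|^2\le\|a-a'\|^2 .
\end{equation}
The optimality condition for $z=\Theta_ka$ is $a_i-z_i=t_k\sum_{l\ne i}s_{il}$, where $s_{il}\in[-1,1]$ is the sign of $z_i-z_l$ whenever this difference is nonzero. So each entry moves by at most $nt_k$. If $z_i>z_j$, then $s_{il}\ge s_{jl}$ for $l\ne i,j$, and subtracting the two conditions gives $a_i-a_j>2t_k$. In other words,
\begin{equation}\label{merge}
|a_i-a_j|\le2t_k\ \Rightarrow\ (\Theta_ka)_i=(\Theta_ka)_j .
\end{equation}

View a cloud as a $d\times n$ matrix, and apply $\Theta_k$ and the sorting map to each row. Put $x^{(0)}=x$, $x^{(k+1)}=\Theta_kx^{(k)}$ and $R_kx=x^{(k)}-x^{(k+1)}$. By \eqref{merge}, the rows of $x^{(k)}$ are constant for large $k$, and then $R_kx=0$. Let
\[
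Y_kx=(2^{-j}R_{k+j}x)_{j\ge0}.
\]
On our finite set, $Y_kx$ is a cloud of $n$ points in a fixed finite dimensional space, and it depends equivariantly on $x$. By \eqref{firm}, $\sum_k\|R_kx-R_kx'\|^2\le\|x-x'\|^2$. Hence each $Y_k$ is $1$-Lipschitz, and $\sum_k\|Y_kx-Y_kx'\|^2\le\frac43\|x-x'\|^2$. Translate the maps of Lemma \ref{onescale} so that $F_s(0)=0$. Then
\[
\Phi(x)=\sort(x)\oplus\bigoplus_{k\ge0}F_{t_k/100}(Y_kx)
\]
is invariant and $2$-Lipschitz.

For the lower bound, let $W=W(x,x')=\|x-x'\|\ge1$, and choose $k$ with $t_k\le W<t_{k+1}$. Put $W'=W(Y_kx,Y_kx')$. If $W'\ge W/14$, then Lemma \ref{onescale} gives $W\preceq\|\Phi(x)-\Phi(x')\|$. So assume $W'<W/14$, and let $\pi$ be a permutation with $\|Y_kx-\pi Y_kx'\|=W'$.

We claim that $\pi$ fixes $x'^{(j)}$ for all $j\ge k+3$. This is clear for large $j$. Suppose that $\pi$ fixes $x'^{(j+1)}$. Since $\|Y_kx'-\pi Y_kx'\|\le2W$ and $x'^{(j-1)}=R_{j-1}x'+R_jx'+x'^{(j+1)}$, we have
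\[
\|x'^{(j-1)}-\pi x'^{(j-1)}\|\le2^{j-k+2}W\le2t_{j-1}.
\]
By \eqref{merge}, $\pi$ fixes $x'^{(j)}$. The claim follows by downward induction.

Next let $a,a'$ be corresponding rows of $x,x'$, and choose a permutation $\pi'$ with $\|a-\pi'a'\|=\|\sort a-\sort a'\|\le W$. Then $\|a'-\pi'a'\|\le2W\le2t_{k+2}$. By \eqref{firm} the same bound holds for $a'^{(k+2)}$, and by \eqref{merge} $\pi'$ fixes $a'^{(k+3)}$. Using \eqref{firm} again,
\[
\|a^{(k+3)}-a'^{(k+3)}\|=\|a^{(k+3)}-\pi'a'^{(k+3)}\|\le\|\sort a-\sort a'\| .
\]
Summing over the rows and using the claim gives $\|x^{(k+3)}-\pi x'^{(k+3)}\|\le\|\sort x-\sort x'\|$.

Finally, write $x=(x-x^{(k)})+R_kx+R_{k+1}x+R_{k+2}x+x^{(k+3)}$, and likewise for $x'$. The first term has norm at most $2n^{-3}t_k\sqrt{nd}\le W/8$. Therefore
\[
W\le\|x-\pi x'\|\le W/4+7W'+\|\sort x-\sort x'\| .
\]
This gives $\|\sort x-\sort x'\|\ge W/4$. So $W\preceq\|\Phi(x)-\Phi(x')\|$ in all cases.
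\end{proof}

\subsection{Few measurements}

\begin{corollary}\label{few}
For $0<\eps<1$ there is an $S_n$-invariant $1$-Lipschitz map $\Psi:(\R^m)^n\to\R^q$, with $q\le Cmn\log(n/\eps)$, such that $\|\Psi(x)-\Psi(x')\|\ge W(x,x')/(4D_n)$ whenever $\|x\|,\|x'\|\le1$ and $W(x,x')\ge\eps$.
\end{corollary}

\begin{proof}
Let $\eps'=\eps/(12D_n)$, and take an $\eps'$-net of the unit ball with at most $(3/\eps')^{mn}$ points. The Johnson--Lindenstrauss lemma \cite{JL} maps its image under $\Phi$ into $\R^q$, multiplying each distance by a factor in $[1/2,1]$. This defines an invariant $1$-Lipschitz map on the union of the orbits of the net. Extend it by Kirszbraun's theorem and average over $S_n$. The values on the net are unchanged. Approximating $x$ and $x'$ by points of the net gives $\|\Psi(x)-\Psi(x')\|\ge W(x,x')/(2D_n)-3\eps'$.
\end{proof}

\subsection{Unordered collections of orbits}

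\begin{corollary}
For every metric space $Y$, the space $Y^n/S_n$ with the quadratic matching distance satisfies $c_2(Y^n/S_n)\le D_n\,c_2(Y)$.
\end{corollary}

\begin{proof}
Apply an embedding of $Y$ to each entry. A finite family of the resulting clouds lies in a finite dimensional space, where Theorem \ref{main} applies.
\end{proof}

For example, let $Y$ be a space of signals modulo cyclic translation, as in \cite{CCC}. Then unordered collections of $n$ signals, each known up to its own translation, can be represented with only $n^{o(1)}$ times the distortion needed for one signal.

\section{Conclusions, open questions and final remarks}\label{remarks}

For $m\ge3$ the Euclidean distortion of $(\R^m)^n/S_n$ is unbounded in $n$, and Theorem \ref{main} shows that it is $n^{o(1)}$. In particular, the $\sqrt n$ barrier of \cite{DWTLB} comes from sorting and not from the quotient. We do not determine the exact growth. Our proof loses a power of $\log n$ in each routing operation, because it bounds the two signs separately. A polylogarithmic bound by this method would have to use cancellation between levels.

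A second question concerns the number of measurements. Corollary \ref{few} is restricted to a prescribed precision. We do not know whether $n^{o(1)}$ distortion is possible for all pairs with a number of measurements that is nearly linear in $mn$.

Finally, we make no claim about efficient computation. The map $F$ has very many coordinates. Its weights, however, are given by a convex program, a contraction and a branching process, which suggests sampling the coordinates. Whether this leads to a polynomial time embedding with subpolynomial distortion is left open.

\begin{thebibliography}{99}

\bibitem{And} C. Anderson, \emph{Bilipschitz polarization of orthogonal quotients}, arXiv:2612.00493.

\bibitem{ANN} A. Andoni, A. Naor and O. Neiman, \emph{Snowflake universality of Wasserstein spaces}, Ann. Sci. \'Ec. Norm. Sup\'er. 51 (2018); arXiv:1509.08677.

\bibitem{BHS} R. Balan, N. Haghani and M. Singh, \emph{Permutation invariant representations with applications to graph deep learning}, arXiv:2203.07546.

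\bibitem{BDMQV} B. Blum-Smith, H. Derksen, D. G. Mixon, Y. Qaddura and B. Vose, \emph{Estimating the Euclidean distortion of an orbit space}, arXiv:2506.04425.

\bibitem{CCC} J. Cahill, A. Contreras and A. Contreras Hip, \emph{Complete set of translation invariant measurements with Lipschitz bounds}, arXiv preprint, March 2019.

\bibitem{CIM} J. Cahill, J. W. Iverson and D. G. Mixon, \emph{Towards a bilipschitz invariant theory}, Appl. Comput. Harmon. Anal. 72 (2024).

\bibitem{CIMP} J. Cahill, J. W. Iverson, D. G. Mixon and D. Packer, \emph{Group-invariant max filtering}, arXiv:2205.14039.

\bibitem{Cha} M. Charikar, \emph{Similarity estimation techniques from rounding algorithms}, STOC 2002.

\bibitem{DR} A. Das and C. Rosendal, \emph{A sphere obstruction for the Hilbert shift quotient}, arXiv:2610.31468.

\bibitem{DWTLB} N. Dym, M. Wellershoff, E. Tsoukanis, D. Levy and R. Balan, \emph{Quantitative bounds for sorting-based permutation-invariant embeddings}, arXiv:2510.22186.

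\bibitem{HRG} B. Haeupler, H. R\"acke and M. Ghaffari, \emph{Hop-constrained expander decompositions, oblivious routing, and distributed optimization}, STOC 2022.

\bibitem{HR} I. Haviv and O. Regev, \emph{The Euclidean distortion of flat tori}, J. Topol. Anal. 5 (2013).

\bibitem{HJBV} T. D. Hocking, A. Joulin, F. Bach and J.-P. Vert, \emph{Clusterpath: an algorithm for clustering using convex fusion penalties}, ICML 2011.

\bibitem{IT} P. Indyk and N. Thaper, \emph{Fast image retrieval via embeddings}, Workshop on Statistical and Computational Theories of Vision, 2003.

\bibitem{JL} W. B. Johnson and J. Lindenstrauss, \emph{Extensions of Lipschitz mappings into a Hilbert space}, Contemp. Math. 26 (1984).

\bibitem{LN} V. Lafforgue and A. Naor, \emph{A doubling subset of $L_p$ for $p>2$ that is inherently infinite dimensional}, Geom. Dedicata 172 (2014).

\bibitem{Mat} J. Matou\v sek, \emph{Bi-Lipschitz embeddings into low-dimensional Euclidean spaces}, Comment. Math. Univ. Carolin. 31 (1990), 589--600.

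\bibitem{MQ} D. G. Mixon and Y. Qaddura, \emph{Injectivity, stability, and positive definiteness of max filtering}, arXiv:2212.11156.

\bibitem{OR} R. Ostrovsky and Y. Rabani, \emph{Low distortion embeddings for edit distance}, J. ACM 54 (2007).

\bibitem{Roc} R. T. Rockafellar, \emph{Convex Analysis}, Princeton University Press, 1970.

\bibitem{RGHZL} V. Rozho\v n, C. Grunau, B. Haeupler, G. Zuzic and J. Li, \emph{Undirected $(1+\varepsilon)$-shortest paths via minor-aggregates: near-optimal deterministic parallel and distributed algorithms}, STOC 2022.

\end{thebibliography}

\end{document}
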